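\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\pf}{\noindent{\it Proof.\ }}
\newcommand{\ep}{\hfill$\Box$\medskip}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\C}{{\bf C}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cE}{{\cal E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE Frobenius Manifolds With Vanishing $G$-Function}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
All semisimple Frobenius manifolds with vanishing genus one primary free energy are found. The indecomposable ones are the Frobenius manifolds of the simple singularities and, in dimension 12 only, eleven further types obtained by inversion. It is also proved that a smooth projective variety of dimension $\geq 2$ with convergent semisimple quantum cohomology has infinitely many nonzero elliptic Gromov--Witten invariants.
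\end{abstract}

\section{Introduction}

The correlators of the primary fields of a 2D topological field theory are collected, genus by genus, in functions $F_0(t), F_1(t),\dots$ of $n$ variables. The function $F_0$ solves the WDVV equations. It therefore defines a Frobenius manifold $M$ with flat coordinates $t^1,\dots,t^n$, unity $e$, Euler field $E$ and charge $d$ \cite{D1}. If $M$ is semisimple, then Getzler's equation \cite{Ge} determines $F_1$ up to a constant. Its solution is the {\it $G$-function} \cite{DZ,Gi}
\begin{equation}\label{G0}
G=\log\tau-\frac1{24}\log J .
\end{equation}
Here $\tau$ is the isomonodromic tau-function, and $J$ is the Jacobian of the flat coordinates with respect to the canonical ones.

In the topological minimal models the two terms of (\ref{G0}) cancel. The Frobenius manifolds of these models are the bases of versal deformations of the simple singularities. Equivalently, they are the orbit spaces of the Weyl groups $A_n$, $D_n$, $E_6$, $E_7$, $E_8$. We call them {\it $A$-$D$-$E$ manifolds}, and we allow the metric to be multiplied by any nonzero constant. Their charge is $1-2/h$, where $h$ is the Coxeter number. The vanishing of their $G$-function was conjectured by Givental \cite{Gi} and proved by Hertling \cite{He} and Strachan \cite{S}.

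Which other semisimple Frobenius manifolds have $G=0$? Among the orbit spaces of finite Coxeter groups there are no others, as the explicit formulae of \cite{DZ,S} show. To our knowledge the question has been answered only within such explicit families. A general semisimple Frobenius manifold is a germ described by Painlev\'e transcendents, and nothing is known in advance about its monodromy or its degrees.

One might expect the $A$-$D$-$E$ list to be complete, but it is not. The WDVV equations have an inversion symmetry \cite[Appendix B]{D1}, which changes $G$ by a multiple of $n-12$ \cite{S}. We prove that this is the only other source of examples.

Frobenius manifolds will be considered as germs, up to analytic continuation. We call $M$ {\it indecomposable} if it is not a product of Frobenius manifolds of smaller dimension. The $G$-function of a product is the sum of those of the factors, so it is enough to classify the indecomposable manifolds. We say that $G$ is {\it entire} if it extends to an entire function of the flat coordinates.

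\medskip
\noindent{\bf Main Theorem}\quad{\it
1. An indecomposable semisimple Frobenius manifold has constant $G$-function if and only if it is either an $A$-$D$-$E$ manifold, or the inversion of a product of $A$-$D$-$E$ manifolds of one of the types
\begin{equation}\label{list}
A_1^{12},\ A_2^6,\ A_3^4,\ A_4^3,\ D_4^3,\ A_6^2,\ A_7D_5,\ D_6^2,\ E_6^2,\ A_{12},\ D_{12}.
\end{equation}
For $A_1^{12}$ the metrics of the factors must be scaled so that $\langle e,e\rangle=0$.

2. If a semisimple Frobenius manifold of integer charge has an entire $G$-function, then its Stokes matrix $S$ is integral and $S+S^T$ is positive semidefinite.

3. Let $X$ be a connected smooth complex projective variety of dimension $\geq2$. Assume that its even quantum cohomology converges near the large radius limit and is generically semisimple. Then the generating function of its genus one primary Gromov--Witten invariants is not entire. In particular, infinitely many of these invariants are nonzero, even if unit and divisor insertions are excluded.}

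\medskip
The list (\ref{list}) consists of all simply laced root systems of rank 12 whose components have equal Coxeter numbers.

The closest earlier classification is Hertling's theorem \cite[Theorem 5.25]{He} on polynomial Frobenius manifolds with positive degrees. Our first statement assumes neither polynomiality nor positivity. We derive both from the equation $dG=0$ and then apply that theorem. For the projective plane, the singularity of the genus one potential was studied in \cite{DI,GT}. The third statement shows that a singularity is present for every variety of the class considered.

The proof studies the analytic continuation of $M$ near the places where two canonical coordinates collide. The equation $dG=0$ leaves only two possible local exponents there, and this forces the monodromy group to be finite. The passage from local exponents to finite braid orbits and reflection groups follows the approach of Dubrovin and Mazzocco \cite{DM} to algebraic solutions of Painlev\'e VI.

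Sect.~2 describes the poles of the analytic continuation. In Sect.~3 we obtain expansions near a collision that hold for arbitrary monodromy. The local exponents are computed in Sect.~4, and the proof is completed in Sect.~5.

\section{From Frobenius manifolds to Schlesinger equations}

We recall the description of a semisimple Frobenius manifold in canonical coordinates $u_1,\dots,u_n$ \cite[Lecture 3]{D1}. Latin indices refer to these coordinates and Greek indices to the flat ones. One has $e=\sum\pa_i$ and $E=\sum u_i\pa_i$, and the metric is $\sum\psi_i^2du_i^2$. The rotation coefficients $\gamma_{ij}=\gamma_{ji}$, $i\ne j$, satisfy
\begin{gather}
\pa_k\gamma_{ij}=\gamma_{ik}\gamma_{kj}\quad(i,j,k\ \text{distinct}),\qquad e(\gamma_{ij})=0,\qquad E(\gamma_{ij})=-\gamma_{ij},\label{DE}\\
\pa_j\psi_i=\gamma_{ij}\psi_j\quad(i\neq j),\qquad e(\psi_i)=0,\label{lin}
\end{gather}
and $E(\psi_i)=-\frac d2\psi_i$. Conversely, any solution of these equations with all $\psi_i\neq0$ defines a Frobenius manifold. It is decomposable exactly when the indices split into two nonempty groups with $\gamma_{ij}\equiv0$ between them.

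Put $\psi_{i\al}=\langle\pa_i,\pa_\al\rangle/\psi_i$. The columns of $\Psi=(\psi_{i\al})$ solve (\ref{lin}), the matrix $\Psi^T\Psi$ is constant, and
\begin{equation}\label{flat}
\pa_\al=\sum_i\frac{\psi_{i\al}}{\psi_i}\pa_i,\qquad dt_\al=\sum_i\psi_i\psi_{i\al}du_i,\qquad
c_{\al\beta\gamma}=\sum_i\frac{\psi_{i\al}\psi_{i\beta}\psi_{i\gamma}}{\psi_i}.
\end{equation}
The constant antisymmetric operator $\mu=1-\frac d2-\nabla E$ is not assumed to be diagonalizable. The matrix $V=\Psi\mu\Psi^{-1}$ has entries $V_{ij}=(u_j-u_i)\gamma_{ij}$. Formula (\ref{G0}) means
\begin{equation}\label{G}
dG=\sum_iH_i\,du_i-\frac1{24}\,d\log(\psi_1\cdots\psi_n),\qquad H_i=\frac12\sum_{j\neq i}(u_i-u_j)\gamma_{ij}^2 .
\end{equation}
One obtains directly the known identities \cite{DZ}
\begin{equation}\label{anom}
\pa_jH_i=\frac12\gamma_{ij}^2\quad(i\ne j),\qquad E(G)=\frac{nd}{48}-\frac14\tr\mu^2 .
\end{equation}
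We also use $\Gamma_{ij}=\pa_j\log\psi_i=\gamma_{ij}\psi_j/\psi_i$ for $i\neq j$. For distinct $i,j,k$,
\begin{gather}
\Gamma_{ij}\Gamma_{ji}=\gamma_{ij}^2,\qquad \psi_i^2\Gamma_{ij}=\psi_j^2\Gamma_{ji},\label{Ga1}\\
\pa_k\Gamma_{ij}=\Gamma_{ik}\Gamma_{kj}+\Gamma_{ij}\Gamma_{jk}-\Gamma_{ij}\Gamma_{ik}.\label{Ga2}
\end{gather}

Suppose that $d\neq1$ and $\langle e,e\rangle=\sum\psi_i^2=0$. The second condition is automatic if $d\ne0$. The function $f=\frac1{1-d}\sum u_i\psi_i^2$ has degree $1-d$ and satisfies $\pa_if=\psi_i^2$ and $e(f)=0$. The {\it inversion} $\hat M$ is defined by
$$
\hat\psi_i=\psi_i/f,\qquad \hat\gamma_{ij}=\gamma_{ij}-\psi_i\psi_j/f .
$$

\begin{lemma}[\cite{D1,S}]\label{inv}
$\hat M$ is a Frobenius manifold of charge $2-d$. Its inversion is $M$, and
$$
\hat G=G+\frac{n-12}{24}\log f+{\rm const}.
$$
\end{lemma}
\pf Equations (\ref{DE}), (\ref{lin}) are checked by substitution, and $\hat f=-1/f$. Further, $\hat\gamma_{ij}^2=\gamma_{ij}^2-\pa_i\pa_j\log f$. Hence
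$$
\hat H_i-H_i=\tfrac12(E-u_ie)\,\pa_i\log f=-\tfrac12\pa_i\log f,
$$
and the formula follows from (\ref{G}).\ep

\noindent{\bf Example 2.1.} Let $c_1,\dots,c_{12}$ be nonzero numbers with zero sum, and let $f=\sum c_iu_i$. The metric $f^{-2}\sum c_i\,du_i^2$ defines a Frobenius manifold of charge 2. Up to constants $\tau=f^{-1/2}$ and $J=f^{-12}$, so $G=0$. This is the type $A_1^{12}$.

\medskip
Let $\pi_i$ be the operator of multiplication by $\pa_i$, written in the flat frame. Thus $\langle\pi_i\pa_\al,\pa_\beta\rangle=\psi_{i\al}\psi_{i\beta}$. For every constant $\kappa$ the system
\begin{equation}\label{Sch}
dY=\sum_iA_i\,d\log(\lambda-u_i)\,Y,\qquad A_i=-\pi_i(\mu+\kappa),
\end{equation}
is integrable in $(\lambda,u)$, that is, the $A_i$ solve the Schlesinger equations \cite{D1,Man}. By the theorem of Malgrange and Miwa \cite{Mal,Mi}, every solution of these equations continues meromorphically to the universal covering $\cC$ of $\{u\in\C^n:\ u_i\ne u_j\}$. Taking $\mu+\kappa$ invertible, we see that the $\pi_i$ are meromorphic on $\cC$. Hence so are $\psi_i^2$, $\Gamma_{ij}$ and $H_i$.

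Denote by $\Theta\subset\cC$ the union of the polar sets of the $\pi_i$. It is invariant under the flows of $e$ and $E$, because $e(\pi_i)=0$ and $E(\pi_i)=[\pi_i,\mu]$.

\begin{lemma}\label{poles}
Let $M$ be indecomposable. Along every component of $\Theta$ all $\psi_i$ and all $\psi_{i\al}$ have poles of order exactly one. The form $dG$ has a logarithmic pole there with residue $(n-12)/24$.
\end{lemma}
\pf Let $w=0$ be a reduced equation of the component near a generic point. The $\psi_{i\al}$ and $\gamma_{ij}$ are Laurent series in $w^{1/2}$. Put $\nu_i=\pa_iw|_{w=0}$ and $I=\{i:\nu_i\not\equiv0\}$. Invariance of $\Theta$ gives $\sum\nu_i=\sum u_i\nu_i=0$, so $|I|\geq3$.

By (\ref{Ga1}) the limit $a_{ij}=(w\gamma_{ij})|_{w=0}$ exists, and it vanishes unless $i,j\in I$. Not all $a_{ij}$ vanish. Otherwise $\gamma_{ij}=O(w^{-1/2})$, and $\Psi$ would be bounded by (\ref{lin}).

The leading term of (\ref{DE}) is $-\nu_ka_{ij}=a_{ik}a_{kj}$. It implies that $a_{ij}\neq0$ for all $i\neq j$ in $I$, and then that
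$$
a_{ij}^2=\nu_i\nu_j,\qquad a_{ij}a_{jk}a_{ki}=-\nu_i\nu_j\nu_k\qquad(i,j,k\in I\ \text{distinct}).
$$

Let $(\varphi_i)_{i\in I}$ be a nonzero Laurent solution of $\pa_j\varphi_i=\gamma_{ij}\varphi_j$, $i\ne j\in I$, with leading term $w^p(v_i)$. Then $p\,\nu_jv_i=a_{ij}v_j$, so all $v_i\neq0$. Multiplying three of these relations around a triangle gives $p^3=-1$. Thus all the $\varphi_i$ have simple poles.

For $l\notin I$ the vector $(\gamma_{il})_{i\in I}$ solves these equations and has $a_{il}=0$. So it vanishes identically. Since $M$ is indecomposable, $I$ must contain all the indices. The statement on $\Psi$ follows.

Finally, (\ref{anom}) gives $\pa_jH_i\sim\nu_i\nu_j/2w^2$. Hence $H_i\sim-\nu_i/2w$, and the residue of $dG$ is $-\frac12+\frac n{24}$.\ep

\begin{cor}\label{units}
Let $M$ be indecomposable with $G$ entire. Then the $\psi_i^2$ have no zeros outside $\Theta$, and the ratios $\psi_i^2/\psi_j^2$ have neither zeros nor poles on $\cC$. If $G$ is constant and $n\neq12$, then $\Theta=\emptyset$.
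\end{cor}
\pf Outside $\Theta$ the functions $\psi_i^2$ and $V_{ij}^2=-\tr(\pi_i\mu\pi_j\mu)$ are holomorphic, and so are the forms $dt_\al$. Hence $dG$ is holomorphic there, and (\ref{G}) shows that no $\psi_i^2$ vanishes. The rest follows from Lemma \ref{poles}.\ep

Now take $\kappa=\frac12$. In the frame $\chi=\Psi Y$ the $\lambda$-part of (\ref{Sch}) is
\begin{equation}\label{per}
(U-\lambda)\,\frac{d\chi}{d\lambda}=\left(V+\tfrac12\right)\chi,\qquad U={\rm diag}(u_1,\dots,u_n).
\end{equation}
The expression $(\chi,\chi')=\chi^T(U-\lambda)\chi'$ does not depend on $\lambda$. It is a nondegenerate symmetric form on the space of solutions.

The residue $A_i$ has rank one and trace $-\frac12$. So the monodromy around $u_i$ is the reflection in a vector $r_i$ with $(r_i,r_i)=2$. A distinguished system of paths from a point near infinity to the $u_i$ thus gives a tuple $(r_1,\dots,r_n)$, defined up to signs. Other distinguished systems are obtained by the {\it Hurwitz moves}
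$$
(\dots,r,r',\dots)\mapsto(\dots,r'-(r,r')r,\ r,\dots)
$$
and their inverses.

For a system of parallel rays the Gram matrix $\big((r_i,r_j)\big)$ equals $S+S^T$, where $S$ is the unitriangular Stokes matrix. See \cite{BJL}, \cite[Lecture 5]{D2} and, for degenerate cases, \cite{Gu}. Note that
\begin{equation}\label{trace}
\tr(\text{monodromy along the simple loop around }u_i,u_j)=n-4+(r_i,r_j)^2 ,
\end{equation}
where the loop follows the two chosen paths.

\section{Expansions near a collision}

Let $n\geq3$. By translation invariance we may put $u_2=0$. Write
$$
u_1=x=e^s,\qquad v=(u_3,\dots,u_n).
$$
A {\it collision chart} is a lift to $\cC$ of a set $\{\re s<s_0\}\times B$, where $B$ is a small polydisc of tuples of distinct nonzero numbers. We allow any renumbering of the $u_i$, and we shrink $B$ when necessary.

For generic monodromy the behaviour of the $A_i$ as $x\to0$ is classical \cite{J}. We need a statement with no genericity assumption. Expansions of a similar kind were considered by Vyugin \cite{V}. The use of Fredholm determinants below follows Gavrylenko and Lisovyy \cite{GL}.

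Fix a countable ${\bf Q}$-subspace $\Lambda\subset\C$ containing 1. Let $\cE$ be the set of series
\begin{equation}\label{ser}
\sum_{N\geq0}\ \sum_{a,p}c_{N,a,p}(v)\,s^pe^{(N+a)s},\qquad a\in\Lambda,\quad p\in{\bf Z}_{\geq0},
\end{equation}
where each inner sum is finite, the coefficients are holomorphic in $B$, and for some $C$
$$
|a|+p\leq C\sqrt{N+1},\qquad \sum_{a,p}|c_{N,a,p}(v)|\leq C^{N+1}.
$$
This is a ring closed under differentiation. In a sector $|\arg(-s)|\leq\frac\pi2-\epsilon$ the series converge absolutely for large $|s|$. For large $N_0$ the terms with $N\geq N_0$ contribute $O(e^{-cN_0|s|})$, with $c>0$ depending only on the sector.

For a direction $\phi=\arg(-s)\in(-\frac\pi2,\frac\pi2)$ put
$$
\ord a=\re(ae^{i\phi}),\qquad\text{so that}\quad|e^{as}|=e^{-|s|\ord a}.
$$
The direction is {\it generic} if $\ord a\neq0$ for all nonzero $a\in\Lambda$. This excludes only countably many $\phi$.

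Collect like terms in (\ref{ser}). Only finitely many exponents have $\ord$ below a given bound. Hence a nonzero quotient $F$ of two elements of $\cE$ satisfies
\begin{equation}\label{asy}
F=c(v)\,s^pe^{as}\,(1+o(1)),\qquad c\not\equiv0,\quad p\in{\bf Z},
\end{equation}
in a small sector around any generic direction. This holds locally uniformly for $v$ outside a hypersurface. By Cauchy's estimates the derivatives of the term $o(1)$ in $s$ and $v$ are again $o(1)$. We call $a$ the {\it exponent} of $F$ in this direction.

\begin{prop}\label{exp}
On any collision chart, for a suitable $\Lambda$, the entries of the $\pi_i$ are quotients of elements of $\cE$.
\end{prop}
\pf It suffices to treat the $A_i$, with $\mu+\kappa$ invertible. Choose a point $(s_*,v_*)\notin\Theta$ and a number $r$ with $|e^{s_*}|<r<\min_{k\ge3}|u_k|$. Shrink $B$ around $v_*$ so that $\{s_*\}\times B$ misses $\Theta$.

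Near the circle $|\lambda|=r$ a fundamental solution of (\ref{Sch}) has the form
$$
Y(\lambda;s_*,v)=\Omega(\lambda;v)\lambda^L .
$$
Here $L$ is a constant matrix, and $\Omega$ is single-valued and invertible. Let $\Lambda$ be spanned by 1 and the eigenvalues of $L$. Put $\xi=e^{s-s_*}$.

Let $|\xi|<1$ and $(s,v)\notin\Theta$. Continue $Y$ from $(s_*,v_*)$ to $(s_*,v)$, and then to $(s,v)$ along a path in $|\xi|\le1$ that avoids $\Theta$. We compare $Y$ with its initial values in three regions.

The $ds$-component of (\ref{Sch}) is holomorphic in $|\lambda|\geq r$ and vanishes at $\lambda=\infty$. So
$$
Y(\lambda;s,v)=(1+R(\lambda))\,Y(\lambda;s_*,v),
$$
where $1+R$ is holomorphic and invertible in $|\lambda|\geq r$, and $R(\infty)=0$.

In the variable $\zeta=\lambda/\xi$, the $ds$- and $dv$-components of (\ref{Sch}) are holomorphic in $|\zeta|\leq r$. So
$$
Y(\xi\zeta;s,v)=Z(\zeta)\,Y(\zeta;s_*,v_*),
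$$
where $Z$ is holomorphic and invertible in $|\zeta|\le r$.

Finally, $Y(\lambda;s,v)\lambda^{-L}$ is holomorphic and invertible in $r|\xi|\leq|\lambda|\leq r$. Write it as $P(\lambda)+Q(\lambda/\xi)\xi^{-L}$, where $P$ contains the nonnegative powers of the variable and $Q$ the negative ones.

On the circle $|\lambda|=r$ we obtain
\begin{equation}\label{RH}
\begin{aligned}
P(\lambda)-R(\lambda)\Omega(\lambda;v)+Q(\lambda/\xi)\,\xi^{-L}&=\Omega(\lambda;v),\\
Q(\lambda)-Z(\lambda)\Omega(\lambda;v_*)+P(\xi\lambda)\,\xi^{L}&=0 .
\end{aligned}
\end{equation}
Regard the left side as an operator $T$, applied to $(P,Q,R,Z)$ in the corresponding Hardy spaces, with values in $L^2\oplus L^2$. This operator is invertible. Indeed, multiply the unknown functions in the three regions on the right by the inverses of the three matrices just found. The equations with an arbitrary right side then become an additive jump problem on two circles, normalized by zero at infinity. Cauchy integrals give its unique solution.

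The terms of $T$ containing $\xi$ form a trace class operator. So the remaining part, which depends only on $v$, is Fredholm of index zero. After adding a constant operator of finite rank and shrinking $B$, it becomes an invertible operator $T_1(v)$. Expanding $P$ and $Q$ in powers of $\lambda$ gives
$$
T_1^{-1}T=1+\sum_\nu \xi^{j(\nu)}z_\nu\;p_\nu(v)\otimes q_\nu .
$$
Here the vectors $p_\nu$ and the covectors $q_\nu$ are uniformly bounded. Each $z_\nu$ is 1 or an entry of $\xi^{\pm L}$. The numbers $j(\nu)$ are nonnegative integers, and each value is taken a bounded number of times. The Fredholm determinant of this operator is
$$
\sum_{I\ \rm finite}\ \prod_{\nu\in I}\xi^{j(\nu)}z_\nu\cdot\det\big(q_\nu(p_{\nu'})\big)_{\nu,\nu'\in I}.
$$
The minors are bounded by $C^{|I|}$, by Hadamard's inequality. If $\sum_{\nu\in I}j(\nu)=N$, then $|I|\leq C\sqrt{N+1}$, and there are at most $C^{N+1}$ such sets $I$. So the determinant belongs to $\cE$.

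The same is true after adding one more operator of rank one. By Cramer's rule, any continuous linear functional of the solution of (\ref{RH}) is a quotient of elements of $\cE$. This applies to the values of $R$ and $dR/d\lambda$ at fixed points. It therefore applies to the values of $\sum A_i/(\lambda-u_i)$ at $n$ distinct large points $\lambda$. The $A_i$ are recovered from these values by a linear system whose coefficients are rational in $x$ and $v$.\ep

\begin{lemma}\label{indic}
Let $F$ be a quotient of elements of $\cE$ with neither zeros nor poles on the chart. Then its exponent is the same in all generic directions. For $k\geq3$ the function $\pa_k\log F$ either vanishes identically or has a real exponent in every generic direction.
\end{lemma}
\pf First let $F\not\equiv0$ be any quotient that is holomorphic on the chart. Fix $v$ outside the zeros of all nonzero collected coefficients of its numerator and denominator.

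As $\rho\to+\infty$, the functions $\rho^{-1}\log|F(\rho s)|$ tend almost everywhere in the left half-plane to $h(s)=\re(as)$, where $a$ is the exponent in the direction of $s$. They also converge in $L^1_{\rm loc}$. Indeed, the corresponding functions for the numerator and the denominator are subharmonic and locally uniformly bounded above, so \cite[Theorem 4.1.9]{Ho} applies. Thus $h$ is subharmonic. It is also continuous, piecewise linear and homogeneous of degree one. Hence it is convex.

If $F$ has no zeros, then $-h$ is convex too, so $h$ is linear. This is the first claim.

Now apply the same argument to $\pa_k\log F$. It is holomorphic, and by (\ref{asy}) it is bounded along generic rays. So its function $h$ is convex and nonpositive. Each linear piece $\re(as)$ of a convex function lies below that function. Hence $\re(as)\leq0$ in the whole left half-plane, and $a$ is real.\ep

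\section{From collisions to reflection groups}

Let $n\ge3$. Fix a collision chart and a generic direction. All limits are taken in this direction, for generic $v$. The indices $k,l$ will be $\geq3$. Denote by $2\theta_i$ the exponent of $\psi_i^2$, and put
$$
y=1+\theta_1+\theta_2,\qquad m=\#\{k\geq3:\ \theta_k\neq0\}.
$$
Since $\pa_1=\pa_x$ and $\pa_2=-\pa_x-\sum\pa_k$, formula (\ref{asy}) gives
\begin{equation}\label{lim}
x\Gamma_{i1}\to\theta_i,\qquad x\Gamma_{i2}\to-\theta_i,\qquad \Gamma_{ik}\to g_{ik}(v)
\end{equation}
with finite $g_{ik}$.

\begin{lemma}\label{loc}
(a) Each $\theta_k$ equals $0$ or $y$. If $m>0$, then $\ord y>0$.

(b) $x^2\gamma_{12}^2\to-\theta_1\theta_2$, \ $x\gamma_{1k}^2\to0$, \ $x\gamma_{2k}^2\to0$, and the $\gamma_{kl}$ are bounded.

(c) If $\theta_1\theta_2\neq0$, then $\theta_1=\theta_2$. If exactly one of $\theta_1,\theta_2$ is nonzero, then its $\ord$ is positive.

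(d) $dG/ds\to-\frac1{24}\,(12\theta_1\theta_2+\theta_1+\theta_2+my)$.

(e) If $\theta_1=\theta_2=\theta$, then $\|\Psi\|=O(e^{(|\ord\theta|+\epsilon)|s|})$ for every $\epsilon>0$. This holds at bounded distance from the ray, locally uniformly in $v$.

(f) The reflection vectors of the colliding pair satisfy $(r_1,r_2)^2=4\sin^2\big(\pi\sqrt{\theta_1\theta_2}\,\big)$.
\end{lemma}
\pf The terms of order $x^{-2}$ in the equation (\ref{Ga2}) for $\pa_2\Gamma_{k1}$ give
$$
\theta_k=\theta_k(\theta_k-\theta_1-\theta_2).
$$
So $\theta_k$ is $0$ or $y$. If $\theta_k=y\neq0$, then by (\ref{Ga1}) the bounded function $\Gamma_{1k}\Gamma_{2k}$ has exponent $-2+4y-2\theta_1-2\theta_2=2y$. This proves (a).

The terms of order $x^{-1}$ in the equations for $\pa_k\Gamma_{12}$ and $\pa_k\Gamma_{21}$ give
$$
(\theta_k-\theta_1)g_{1k}+\theta_1g_{2k}=0,\qquad \theta_2g_{1k}+(\theta_k-\theta_2)g_{2k}=0 .
$$
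The determinant of this system is $\theta_k(\theta_k-\theta_1-\theta_2)=\theta_k$. Hence $\theta_kg_{1k}=\theta_kg_{2k}=0$. Now (b) follows from (\ref{Ga1}) and (\ref{lim}).

Claim (c) follows from $\psi_2^2/\psi_1^2=\Gamma_{12}/\Gamma_{21}$. Claim (d) follows from (a), (b) and (\ref{G}).

By (\ref{lin}), $\Psi$ solves a linear equation in $s$ whose nonzero coefficients are $\pm x\gamma_{1j}$. By (b) its matrix tends to a constant matrix with eigenvalues $\pm\theta$ and $0$. This gives (e).

For (f), use (b) to choose $\rho=\rho(s)\to0$ with $x/\rho\to0$, $\rho\gamma_{1k}^2\to0$ and $\rho\gamma_{2k}^2\to0$. Restrict (\ref{per}) to the circle $|\lambda|=\rho$, and substitute $\chi_k=\rho^{1/2}\tilde\chi_k$ for $k\geq3$. The matrix of the resulting equation for $\lambda\,d/d\lambda$ tends uniformly to a constant matrix with eigenvalues
$$
-\tfrac12\pm\sqrt{\theta_1\theta_2},\ 0,\dots,0 .
$$
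The trace of the monodromy along the circle does not depend on $s$. So it equals $n-2-2\cos\big(2\pi\sqrt{\theta_1\theta_2}\,\big)$. Compare this with (\ref{trace}).\ep

\begin{prop}\label{coll}
Let $M$ be indecomposable, $n\geq3$, and let $G$ be entire. Then at every collision
$$
(r_1,r_2)\in\{0,\ \pm1,\ \pm2,\ \pm2\sin(\pi d/2)\}.
$$
If $G$ is constant, then in every generic direction all $\theta_k=0$ and $\theta_1=\theta_2\in\{0,-\frac16\}$. Correspondingly, $(r_1,r_2)=0$ or $\pm1$.
\end{prop}
\pf If $\theta_1\theta_2=0$, then $(r_1,r_2)=0$. If moreover $G$ is constant, then $\theta_1+\theta_2+my=0$ by Lemma \ref{loc}(d). Each of the three summands is zero or has positive $\ord$. So all three vanish, and $m=0$.

From now on $\theta_1=\theta_2=\theta\neq0$, so that $y=1+2\theta$. The condition $dG/ds\to0$ reads
\begin{equation}\label{quad}
3y^2+(m-5)y+2=0 .
\end{equation}
It holds whenever $G$ is constant. It also holds whenever $\ord y>0$. Indeed, $dt_\al/ds=x\psi_1\psi_{1\al}$ then decays exponentially along the ray, by Lemma \ref{loc}(e) and the equality
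$$
\ord1+\ord\theta-|\ord\theta|=\min(\ord1,\ \ord y).
$$
So $t$ has a finite limit and $dt/ds\to0$. Since $G$ is entire, $dG/ds\to0$.

\smallskip
{\it The case of real $\theta$.} If $y>0$, then (\ref{quad}) holds. For $m\geq1$ its left side is at least $3y^2-4y+2>0$. So $m=0$, and $y=1$ or $y=\frac23$. As $\theta\neq0$, we get $\theta=-\frac16$ and $(r_1,r_2)=\pm1$.

If $y\leq0$, then $m=0$ and (\ref{quad}) fails, so $G$ is not constant. For $y=0$ we have $(r_1,r_2)=\pm2$. For $y<0$ we have $\Gamma_{1k}=\Gamma_{k1}\psi_k^2/\psi_1^2\to0$. The homogeneity relation $\sum_{j\ne1}(u_j-u_1)\Gamma_{1j}=-\frac d2$ then gives $\theta=-\frac d2$.

\smallskip
{\it The case of nonreal $\theta$ is impossible.} By Lemma \ref{loc}(c),(f), in this case $\theta_1=\theta_2$ is nonreal in every generic direction.

We first show that in each generic direction all the $\theta_k$ are equal. Otherwise $\theta_k=y$ and $\theta_l=0$ for some $k,l$. By (\ref{Ga1}),
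$$
\frac{\pa_1\log(\psi_k/\psi_l)}{\psi_1^2}+\frac{\pa_k\log(\psi_l/\psi_1)}{\psi_k^2}+\frac{\pa_l\log(\psi_1/\psi_k)}{\psi_l^2}=0 .
$$
The first term is nonzero and has exponent $-y$. By Corollary \ref{units} and Lemma \ref{indic}, the other two terms, if nonzero, have exponents in $-2y+{\bf R}$ and in ${\bf R}$ respectively. These exponents are distinct, so one term dominates the others. This is a contradiction.

By Lemma \ref{indic} the number $b=\theta_k-\theta_1$ does not depend on the direction. It equals $-\theta$ or $1+\theta$, so it is nonreal. Choose a generic direction with $\ord(1-2b)>0$. If $\theta_k=y$ there, then $y=2b-1$, contrary to Lemma \ref{loc}(a). So $m=0$ and $y=1-2b$. Then $\ord y>0$, and (\ref{quad}) gives $y\in\{1,\frac23\}$. This contradicts the fact that $b$ is nonreal.\ep

Any simple loop around exactly two of the points $u_i$ can be contracted by moving the configuration into a collision chart. The motion can be chosen to avoid $\Theta$. By (\ref{trace}), Proposition \ref{coll} therefore applies to every off-diagonal entry of every Gram matrix in the Hurwitz orbit.

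\begin{lemma}\label{latt}
Suppose that all off-diagonal entries of all Gram matrices in the Hurwitz orbit of $(r_1,\dots,r_n)$ lie in $\{0,\pm1,\pm2\}$. Then the Gram matrix is positive semidefinite. If they lie in $\{0,\pm1\}$, it is positive definite.
\end{lemma}
\pf Regard the $r_i$ as a basis of an abstract even lattice, and use induction on $n$. Hurwitz moves can take any vector to an end of the tuple without changing the other vectors. So subtuples inherit the hypotheses.

Suppose first that $\pm2$ does not occur, and that the form is not positive definite. We use Ovsienko's argument \cite[\S1.0]{R}. Take a nonzero lattice vector $z=\sum z_ir_i$ with $(z,z)\leq0$ and with $|z|=\sum|z_i|$ minimal. Then $|z|\geq3$. By induction all $z_i\neq0$, and after changing signs all $z_i>0$.

Minimality gives $(z-r_i,z-r_i)\geq2$, that is, $2(z,r_i)\leq(z,z)$. Summing with weights $z_i$ gives $(|z|-2)(z,z)\geq0$. Hence $(z,z)=0$ and all $(z,r_i)=0$.

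By induction the quotient by the line through $z$ is positive definite. The images of the $r_i$ in it are linearly dependent roots of a finite real reflection group. By Carter's lemma \cite{Ca}, the corresponding product of $n$ reflections is not a shortest reflection factorization. Lewis and Reiner \cite[Corollary 1.4]{LR} proved that every such factorization in a finite real reflection group is Hurwitz equivalent to one with two equal adjacent reflections. This produces an entry $\pm2$, a contradiction.

Suppose now that $\pm2$ occurs. After Hurwitz moves and sign changes, $(r_1,r_2)=2$. Put $z=r_1-r_2$. Up to signs, the Hurwitz move on this pair sends it to $(r_1+z,r_2+z)$. The entries stay bounded when the move is iterated, so $z$ is orthogonal to all the $r_i$. The claim follows by induction, applied to $(r_2,\dots,r_n)$.\ep

\noindent{\it Proof of the second part of the Main Theorem.} The factors of a product with entire $G$-function have entire $G$-functions, and the Gram matrix of the product is block diagonal. So we may assume that $M$ is indecomposable. The case $n=1$ is trivial. For $n=2$ the monodromy at infinity gives $(r_1,r_2)^2=4\sin^2(\pi d/2)\in\{0,4\}$. For $n\geq3$ apply Proposition \ref{coll} and Lemma \ref{latt}.\ep

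\section{From reflection groups to flat coordinates}

\begin{prop}\label{poly}
Let $M$ be indecomposable, $n\geq3$, and let $G$ be constant. Then $d$ is rational. If $n\neq12$ or $d\leq1$, then in suitable flat coordinates the potential is a polynomial, and $E=\sum\delta_\al t^\al\pa_\al$ with all $\delta_\al>0$.
\end{prop}
\pf {\it Step 1: a finite covering.} By Proposition \ref{coll} and Lemma \ref{latt}, the $r_i$ are linearly independent and their reflections generate a finite group $W$. The product of these reflections has no nonzero fixed vector. So $\mu+\frac12$ is invertible. In particular $d\neq1$.

Take $\kappa=\frac12$ in (\ref{Sch}). The full braid group acts on $\cC$. It also acts, by Hurwitz moves, on the finite set $W^n$, which contains the tuple of monodromy matrices of $Y$. The stabilizer of this tuple has finite index.

Continue $Y$ along a braid in the stabilizer, starting at a generic point, and call the result $Y'$. The matrix $Y'Y^{-1}$ is single-valued in $\lambda$. It is holomorphic and equal to 1 at infinity, because the $du$-components of (\ref{Sch}) vanish there. It is $O(|\lambda-u_i|^{-1/2})$ at each $u_i$. Hence $Y'=Y$.

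Thus the set of pairs $(u_i,\pi_i)$ is invariant under the stabilizer. The objects (\ref{flat}) descend to the quotient $N^0$ of $\cC$ by this subgroup. This quotient is a finite covering of the space of unordered $n$-tuples of distinct points.

Let $N$ be the normalization of ${\rm Sym}^n\C$ in this covering. It is an irreducible normal affine variety. The field $E$ grades its coordinate ring $\C[N]$ by nonnegative rational numbers. The pieces of bounded degree are finite-dimensional, and the piece of degree zero is $\C$.

We shall use the following extension principle. A holomorphic function on $N^0$ extends to $N$ as soon as it extends across one generic point of each component of $N\setminus N^0$. Indeed, its negative Laurent coefficients then vanish along the whole component, and $N$ is normal.

\smallskip
{\it Step 2: the boundary.} Each component of $N\setminus N^0$ is approached in a collision chart. The half-twist of the colliding pair has an orbit of length 2 on the monodromy tuple if $(r_1,r_2)=0$, and of length 3 if $(r_1,r_2)=\pm1$. So $w,\ u_1+u_2,\ u_3,\dots,u_n$ are local coordinates on $N$, where
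$$
x=w\quad\text{if }\theta_1=\theta_2=0,\qquad\qquad x=w^{3/2}\quad\text{if }\theta_1=\theta_2=-\tfrac16 .
$$
A sufficiently wide strip around a generic ray covers a punctured disc in $w$. So the estimates of Sect.~4 hold in a punctured neighbourhood of a generic boundary point.

In the second case Lemma \ref{loc}(e) gives $\|\Psi\|=O(|w|^{-1/4-\epsilon})$, while $1/\psi_i=O(|w|^{-\epsilon})$. By (\ref{flat}), the coefficients of $dt_\al$ and the functions $c_{\al\beta\gamma}$ are $O(|w|^{-3/4-\epsilon})$. They are single-valued, hence holomorphic.

Further, $dt_1\wedge\dots\wedge dt_n$ is a nonzero constant times $\psi_1\cdots\psi_n\,du_1\wedge\dots\wedge du_n$. The product $\psi_1\cdots\psi_n$ has exact order $w^{-1/2}$, up to a possible power of $\log w$, and $dx=\frac32w^{1/2}dw$. So this holomorphic $n$-form does not vanish at a generic boundary point.

In the first case all these quantities are $O(|w|^{-\epsilon})$, and the same conclusions hold. In both cases the $\pa_\al$ form a holomorphic frame at a generic boundary point.

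By Lemma \ref{poles}, Corollary \ref{units} and (\ref{flat}), the fields $\pa_\al$ are holomorphic on all of $N^0$, including the image of $\Theta$. So they extend to holomorphic derivations on $N$. Their span is preserved by ${\rm ad}\,E$. Hence they have finitely many homogeneous components and are derivations of $\C[N]$.

It follows that ${\rm ad}\,E$ is diagonalizable on their span, with rational eigenvalues. Choose the flat frame so that
$$
[E,\pa_\al]=-\delta_\al\pa_\al,\qquad \delta_\al=1-\tfrac d2-\mu_\al\in{\bf Q}.
$$
Since $\sum\mu_\al=0$, the charge $d$ and the eigenvalues $\mu_\al$ of $\mu$ are rational.

\smallskip
{\it Step 3: the signs of the degrees.} Write $E=\sum E^\al\pa_\al$.

Suppose that $\Theta=\emptyset$. Then $E^\al=dt^\al(E)$ is holomorphic on $N$ by Step 2. It is homogeneous of degree $\delta_\al$, and $\pa_\al E^\al=\delta_\al$. As there are no nonzero functions of negative degree, all $\delta_\al\geq0$.

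Suppose that $\Theta\neq\emptyset$. Then $n=12$ by Corollary \ref{units}. So $d<1$, by the hypothesis and Step 1. Formula (\ref{anom}) gives $\sum\mu_\al^2=d$. Hence $d\geq0$, and $\mu=0$ if $d=0$. If $d>0$, the spectrum of $\mu$ is symmetric and contains $\pm d/2$. Any other eigenvalue therefore satisfies
$$
2\mu_\al^2\leq d-\tfrac12d^2<\tfrac12 .
$$
So $|\mu_\al|<\frac12$ for all $\al$, and in this case all $\delta_\al>0$.

\smallskip
{\it Step 4: $N$ is an affine space.} The commuting derivations $\pa_\al$ do not raise degrees. They therefore generate a connected commutative linear algebraic group acting on $N$. It has an open orbit $O$, which is affine. This orbit contains every smooth point at which the $\pa_\al$ form a frame. We claim that $O=N$.

If $\Theta=\emptyset$, then $O$ contains $N^0$ and meets every boundary component. But the complement of an affine open set has pure codimension one, so it is empty. If $\Theta\neq\emptyset$, then all the $\pa_\al$ lower degrees, so the group is unipotent. Orbits of unipotent groups on affine varieties are closed, and again $O=N$.

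Thus $N$ is smooth, and the invariant fields $\pa_\al$ form a frame everywhere. Their determinant in canonical coordinates is a constant times $(\psi_1\cdots\psi_n)^{-1}$. By Lemma \ref{poles} it would vanish on $\Theta$, so in fact $\Theta=\emptyset$.

At the vertex of the cone $N$ the linearization of $E$ has positive eigenvalues. These are the $\delta_\al$. The homogeneous functions $t^\al=E^\al/\delta_\al$ are flat coordinates with independent differentials at the vertex. Hence $\C[N]=\C[t^1,\dots,t^n]$. By Step 2 the $c_{\al\beta\gamma}$ are holomorphic on $N$. They are homogeneous, so they are polynomials.\ep

\noindent{\it Proof of the first part of the Main Theorem.} We use two known results.

\begin{itemize}
\item A generically semisimple Frobenius manifold with polynomial potential and $E=\sum\delta_\al t^\al\pa_\al$, all $\delta_\al>0$, is a product of orbit spaces of irreducible finite Coxeter groups. Each factor carries its standard structure, up to a scaling of the metric \cite[Theorem 5.25]{He}.
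\item The $G$-function of such an orbit space is constant exactly when the group is simply laced \cite{S}.
\end{itemize}

Let $M$ be indecomposable with constant $G$. If $n=1$, it is of type $A_1$. If $n=2$, then $d\neq0$, the manifold is determined by $d$ up to a scaling of the metric, and
$$
G=\frac{d(1-3d)}{24}\log(u_1-u_2).
$$
So $d=\frac13$, which is the type $A_2$.

Let $n\geq3$. If $n\neq12$ or $d\leq1$, then Proposition \ref{poly} and the two results above show that $M$ is an $A$-$D$-$E$ manifold.

There remains the case $n=12$, $d>1$. By Lemma \ref{inv} the inversion $\hat M$ has charge $2-d<1$ and constant $G$-function. Each of its indecomposable factors has the same two properties, so it is an $A$-$D$-$E$ manifold. The factors have equal charges, hence equal Coxeter numbers, and their ranks add up to 12. The Coxeter numbers of $A_k$, $D_k$, $E_6$, $E_7$, $E_8$ are $k+1$, $2k-2$, $12$, $18$, $30$. This gives exactly the list (\ref{list}), and $M$ is the inversion of $\hat M$.

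Conversely, the inversions of the products (\ref{list}) have constant $G$-function by Lemma \ref{inv}. Their charge is $1+2/h>1$. They are indecomposable, since a factor of dimension less than 12 would be an $A$-$D$-$E$ manifold and would have charge less than 1.\ep

\noindent{\it Proof of the third part of the Main Theorem.} Here $d=\dim X$. The odd cohomology of $X$ vanishes \cite{HMT}, and the genus one potential is the $G$-function \cite{DZ}. Suppose that it is entire. Then $S$ is integral and $S+S^T$ is positive semidefinite, by the second part.

We recall the standard description of the Stokes matrix of quantum cohomology \cite{D2,GGI}. The space of flat sections of the deformed connection is identified with $H=H^*(X,\C)$. It carries a nondegenerate pairing with
$$
[b,a)=[a,Kb),\qquad K=(-1)^d\exp(\pm2\pi i\,c_1(X)).
$$
A point $t$ with distinct $u_i$ and an admissible direction determine a basis of $H$, up to signs, with Gram matrix $S$. When $t$ or the direction varies, this basis changes by mutations and signs. For an ample integral class $\omega$, the shift $t\mapsto t+2\pi i\omega$ preserves the quantum product. It acts on $H$ by the isometry $\exp(\pm2\pi i\omega)$. The signs depend on conventions and play no role.

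As $S$ is real, mutations preserve the real span of the basis. So $\exp(2\pi i\omega)$ preserves this span too. The symmetrized pairing is positive semidefinite on it, and its radical in $H$ is $\ker(1+K)$. A unipotent isometry of a positive definite form is the identity. Hence $\omega$ acts by zero on $H/\ker(1+K)$, and in particular
$$
(1+K)\,\omega=0 .
$$

If $d$ is even, then $1+K$ is invertible. So $\omega=0$, which is absurd.

If $d$ is odd, the equation says that $c_1(X)\cup\omega=0$. Since $d\geq3$, the hard Lefschetz theorem gives $c_1(X)=0$ in $H$. The dimension axiom then shows that $H^{\geq p}*H^{\geq q}\subset H^{\geq p+q}$ for the quantum product at every point. So $\omega$ is nilpotent, contrary to semisimplicity.\ep

\section{Concluding remarks}

\noindent
1. The third part of the Main Theorem gives a lower bound for elliptic invariants. Fix a homogeneous basis $\phi_\al$ of $H^{>2}(X)$ and an ample class $\omega$. Then there is $c>0$ such that
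$$
\big|\langle\phi_{\al_1},\dots,\phi_{\al_k}\rangle_{1,D}\big|\geq c^{\,k+\omega\cdot D}\,k!
$$
for infinitely many choices of the curve class $D$ and of $\al_1\leq\dots\leq\al_k$. Indeed, if for every $c>0$ there were only finitely many such choices, the genus one potential would converge everywhere. The condition $\dim X\geq2$ is necessary, since the genus one potential of ${\bf P}^1$ is linear. Convergence in genus zero is a hypothesis of our statement, and we do not prove it.

\medskip
\noindent
2. The number 12 enters the classification through Lemma \ref{poles}. Along a movable pole $\tau$ has order $-\frac12$ and $J$ has order $-n$, and the two terms of (\ref{G0}) cancel only for $n=12$. The eleven exceptional types all have charge greater than 1. So for $d\leq1$, or for indecomposable manifolds of dimension $n\neq12$, the equation $G=0$ characterizes the topological minimal models and their products.

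\medskip
\noindent
3. The second part of the Main Theorem is only a necessary condition. We have not classified the Frobenius manifolds whose $G$-function is entire but not constant. For them Proposition \ref{coll} allows collisions with $(r_1,r_2)=\pm2$, as happens for ${\bf P}^1$. The monodromy group may then be infinite, and Step 1 of Proposition \ref{poly} does not apply.

\begin{thebibliography}{99}

\bibitem{BJL} W. Balser, W. B. Jurkat, D. A. Lutz, On the reduction of connection problems for differential equations with an irregular singular point to ones with only regular singularities, I, SIAM J. Math. Anal. 12 (1981).

\bibitem{Ca} R. W. Carter, Conjugacy classes in the Weyl group, Compositio Math. 25 (1972).

\bibitem{DI} P. Di Francesco, C. Itzykson, Quantum intersection rings, in: The Moduli Space of Curves, Birkh\"auser, 1995.

\bibitem{D1} B. Dubrovin, Geometry of 2D topological field theories, Lecture Notes in Math. 1620, Springer, 1996.

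\bibitem{D2} B. Dubrovin, Painlev\'e transcendents in two-dimensional topological field theory, in: The Painlev\'e Property: One Century Later, Springer, 1999.

\bibitem{DM} B. Dubrovin, M. Mazzocco, Monodromy of certain Painlev\'e-VI transcendents and reflection groups, Invent. Math. 141 (2000).

\bibitem{DZ} B. Dubrovin, Y. Zhang, Bihamiltonian hierarchies in 2D topological field theory at one-loop approximation, Comm. Math. Phys. 198 (1998).

\bibitem{GGI} S. Galkin, V. Golyshev, H. Iritani, Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures, Duke Math. J. 165 (2016).

\bibitem{GL} P. Gavrylenko, O. Lisovyy, Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions, Comm. Math. Phys. 363 (2018).

\bibitem{Ge} E. Getzler, Intersection theory on $\overline{\cal M}_{1,4}$ and elliptic Gromov--Witten invariants, J. Amer. Math. Soc. 10 (1997).

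\bibitem{Gi} A. Givental, Elliptic Gromov--Witten invariants and the generalized mirror conjecture, in: Integrable Systems and Algebraic Geometry, World Scientific, 1998.

\bibitem{GT} S. Guo, G. Tian, Asymptotics of enumerative invariants in ${\bf CP}^2$, arXiv preprint, 2016.

\bibitem{Gu} D. Guzzetti, On Stokes matrices in terms of connection coefficients, Funkcial. Ekvac. 59 (2016).

\bibitem{He} C. Hertling, Frobenius Manifolds and Moduli Spaces for Singularities, Cambridge University Press, 2002.

\bibitem{HMT} C. Hertling, Yu. Manin, C. Teleman, An update on semisimple quantum cohomology and $F$-manifolds, Proc. Steklov Inst. Math. 264 (2009).

\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.

\bibitem{J} M. Jimbo, Monodromy problem and the boundary condition for some Painlev\'e equations, Publ. RIMS 18 (1982).

\bibitem{LR} J. B. Lewis, V. Reiner, Circuits and Hurwitz action in finite root systems, New York J. Math. 22 (2016).

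\bibitem{Mal} B. Malgrange, Sur les d\'eformations isomonodromiques I: singularit\'es r\'eguli\`eres, in: Math\'ematique et Physique, Progr. Math. 37, Birkh\"auser, 1983.

\bibitem{Man} Yu. Manin, Frobenius Manifolds, Quantum Cohomology, and Moduli Spaces, Amer. Math. Soc., 1999.

\bibitem{Mi} T. Miwa, Painlev\'e property of monodromy preserving deformation equations and the analyticity of $\tau$ functions, Publ. RIMS 17 (1981).

\bibitem{R} C. M. Ringel, Tame Algebras and Integral Quadratic Forms, Lecture Notes in Math. 1099, Springer, 1984.

\bibitem{S} I. A. B. Strachan, Symmetries and solutions of Getzler's equation for Coxeter and extended affine Weyl Frobenius manifolds, Int. Math. Res. Not. (2003).

\bibitem{V} I. Vyugin, Expansions for solutions of the Schlesinger equation at a singular point, in: Painlev\'e Equations and Related Topics, De Gruyter, 2012.

\end{thebibliography}

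\end{document}
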